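# Vecchia approximations of Gaussian processes at arbitrary locations

Claude

*Autonomous unpublished manuscript*

## Abstract

Vecchia approximations and local kriging rely on the screening effect: given nearby values of a Gaussian process, distant values should add little. Existing guarantees require regular designs or deteriorate as locations cluster. We prove screening theorems for Matérn processes of every smoothness and in every dimension, with arbitrary locations and arbitrary noise variances, including zero. In any ball, leave-one-out kriging from the doubled ball is within a factor $1+\varepsilon$ of optimal at all but $C/\varepsilon$ locations. The constant depends only on smoothness and dimension. As a consequence, every design has an ordering in which each conditional variance given $m$ nearest neighbors is within a factor $1+C/m$ of the exact one. The resulting Kullback–Leibler divergence for $n$ variables is $O(n/m)$, which is minimax optimal. Maximum-minimum-distance ordering admits no such bound. For arbitrary orderings, we obtain the same rate up to two logarithmic factors, which are necessary in general. This result covers the joint predictive distributions of the linear-cost response-first methods.

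## 1 Introduction

Gaussian processes (GPs) are standard models for spatial prediction, but direct computation with $n$ variables takes time cubic in $n$. The approximation of Vecchia (1988) orders the variables and lets each condition on only $m$ predecessors, usually the nearest ones. It has been developed by Stein et al. (2004), Datta et al. (2016), and Guinness (2018), among others. Katzfuss et al. (2020) gave a general framework for joint prediction, including methods of linear cost, and applied it to satellite data concentrated along narrow tracks. They showed that the Kullback–Leibler (KL) divergence is nonincreasing in $m$, but did not bound its size.

The strongest published bounds concern regular settings. Schäfer et al. (2021) proved that $m=O(\log^d(n/\varepsilon))$ gives error $\varepsilon$ under maximum-minimum-distance (maxmin) ordering. Their theorem treats noise-free values of a GP whose covariance is the Green's function of an integer-order elliptic problem with zero boundary conditions, and its constants depend on the homogeneity of the design. Kang et al. (2024) derived consequences for inference under similar assumptions. The Wasserstein bounds of Zhu et al. (2024) allow more covariance functions, but depend on the smallest distance between locations and exclude fixed-domain asymptotics. Szabo and Zhu (2024) studied posterior contraction under geometric conditions on the conditioning sets.

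The theory of the underlying screening effect is similarly restricted. Stein (2002) established it for regular grids. Stein (2011) treated certain shrinking configurations, and showed that screening can fail at a given location even for a Matérn process.

We show that such failures are rare in every design. No ball contains more than $C/\varepsilon$ locations at which screening fails by a factor $1+\varepsilon$. From this we determine the worst-case error of the best Vecchia approximation of a Matérn process:

$$
\sup_{\text{locations, noise, variance, range}}\ \ \min_{\text{ordering, conditioning sets of size}\le m}\mathrm{KL}\ \asymp\ \frac nm
\qquad (m\ge m_0,\ n\ge 4m+8). \tag{1}
$$

Nearest neighbors attain this rate in a suitable ordering, with error $O(1/m)$ in every single conditional distribution. No separation, fill-distance, boundary, or nugget assumption is needed. The rate is slower than the one available in the regular setting above, but it cannot be improved at this level of generality.

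Section 2 describes the model. Section 3 states the screening results, and Section 4 applies them to specific methods. Section 5 concludes. Appendices A–C contain the proofs.

## 2 Gaussian-process model and Vecchia approximation

We call an even spectral density $f$ on $\mathbb R^d$ of *Matérn type* with smoothness $\nu>0$ if, for $\alpha=\nu+d/2$, some $\sigma,\kappa>0$, and some $A\ge1$,

$$
A^{-1}\le \frac{f(\omega)}{\sigma^2(\kappa^2+|\omega|^2)^{-\alpha}}\le A,
\qquad
|\partial^\beta f(\omega)|\le A|\omega|^{-|\beta|}f(\omega)\quad(\omega\neq0,\ |\beta|\le d+1),
$$

with these derivatives continuous away from the origin. The Matérn density qualifies with $A$ depending only on $\nu$ and $d$. Geometric anisotropy is allowed at the price of a larger $A$.

Let $y_1(\cdot),\dots,y_q(\cdot)$ be independent mean-zero GPs with covariances $\int e^{\mathrm i\omega\cdot(s-s')}f_l(\omega)\,d\omega$, where each $f_l$ is of Matérn type. We consider

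$$
x_i=\sum_{l=1}^q c_{il}\,y_l(s_i)+\tau_i\epsilon_i,\qquad i=1,\dots,n, \tag{2}
$$

with independent standard normal errors $\epsilon_i$. The locations $s_i\in\mathbb R^d$, the coefficients $c_{il}\in\mathbb R$, and the noise levels $\tau_i\ge0$ are arbitrary, provided that the covariance matrix $\Sigma$ of $\mathbf x$ is nonsingular. Repeated locations are counted with multiplicity.

The usual spatial model has $q=1$ and $c_{i1}=1$. Model (2) also includes mixtures of latent and response variables, spatially varying coefficients, and linear coregionalization. We write $\rho=\max_l 1/\kappa_l$ for the range.

**Constants.** The constants $c,C,m_0$, and those implicit in $\lesssim$ and $\asymp$, depend only on $d$, $q$, $A$, and $\nu_1,\dots,\nu_q$ unless stated otherwise. They do not depend on $n$, the locations, the coefficients, the noise levels, the variances, or the ranges.

Put $v(i\mid P)=\operatorname{var}(x_i\mid\mathbf x_P)$ and $P_i=\{1,\dots,i-1\}$. Conditioning sets $g(i)\subset P_i$ define the Vecchia density $\hat p(\mathbf x)=\prod_i p(x_i\mid \mathbf x_{g(i)})$. Its divergence from the exact density is

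$$
\mathrm{KL}=\mathrm{KL}(p\,\|\,\hat p)=\frac12\sum_{i=1}^n\log\frac{v(i\mid g(i))}{v(i\mid P_i)} \tag{3}
$$

(Katzfuss et al., 2020, proof of Prop. 1).

## 3 The screening effect at arbitrary locations

Let $B$ be a closed ball of radius $r>0$, and let $2B$ be the concentric open ball of radius $2r$. Set $N=\{j:s_j\in 2B\}$.

### 3.1 Local bounds on exact kriging variances

Discarding the variables outside $2B$ gives an upper bound on a kriging variance. A lower bound can be computed from the same locations after damping the low frequencies of the process.

**Proposition 1.** *There are spectral densities $\tilde f_l\le f_l$, determined by $f_l$ and $r$, with the following property. Let $\tilde v$ denote conditional variance in (2) with $\tilde f_l$ in place of $f_l$. If $s_i\in B$ and $i\notin P$, then*

$$
\tilde v(i\mid P\cap N)\ \le\ v(i\mid P)\ \le\ v(i\mid P\cap N).
$$

The densities are constructed in Appendix A. Inside $2B$, the two models differ in effectively a bounded number of directions, however many locations the ball contains.

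### 3.2 How much screening can fail

**Proposition 2.** *For $0<\varepsilon\le1$, all but at most $C/\varepsilon$ of the indices $i$ with $s_i\in B$ satisfy*

$$
v(i\mid N\setminus\{i\})\ \le\ (1+\varepsilon)\,\tilde v(i\mid N\setminus\{i\})\ \le\ (1+\varepsilon)\,v(i\mid\{1,\dots,n\}\setminus\{i\}).
$$

**Proposition 3.** *For every ordering of the variables,*

$$
\sum_{i:\,s_i\in B}\log\frac{v(i\mid P_i\cap N)}{v(i\mid P_i)}\ \le\ C\log(2+\rho/r).
$$

Neither bound grows with the number of locations. Neither requires any locations in $2B\setminus B$ to act as a screen.

## 4 Specific methods and their properties

### 4.1 Peeling ordering

Let $C_d$ be such that a ball of radius 4 can be covered by $C_d$ sets of diameter less than 1, and put $m'=\lfloor m/C_d\rfloor+1$. For distinct locations, the *peeling ordering* is built from last to first. While more than $m+1$ variables remain:

1. Find a smallest closed ball $B$ that is centered at a remaining location and contains at least $m'$ remaining locations. Let $N$ index the remaining locations in $2B$.
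2. Among the remaining $i$ with $s_i\in B$, choose one that minimizes $v(i\mid N\setminus\{i\})/\tilde v(i\mid N\setminus\{i\})$.
3. Assign this variable the last free position, and remove it.

The final $m+1$ variables fill the first positions in any order.

**Proposition 4 (main result).** *Let $m\ge m_0$. Under the peeling ordering, with $g(i)$ consisting of the $\min(m,i-1)$ nearest predecessors,*

$$
1\le\frac{v(i\mid g(i))}{v(i\mid P_i)}\le 1+\frac Cm\quad\text{for every } i,
\qquad\text{and hence}\qquad \mathrm{KL}\le \frac{Cn}{m}.
$$

*If locations are repeated, the same bounds hold for some ordering and some resolution of ties.*

Each step inverts two matrices of order at most $m$. The linear algebra therefore costs $O(nm^3)$, as it does for the Vecchia approximation itself. This count excludes the geometric searches and the evaluation of the covariances associated with $\tilde f_l$.

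### 4.2 Arbitrary ordering

**Proposition 5.** *Fix any ordering.*

1. *Suppose that for each $i$, either $g(i)=P_i$ or there is $r_i\in[r_{\min},r_{\max}]\subset(0,\infty)$ with two properties: $g(i)$ contains all predecessors at distance less than $r_i$ from $s_i$, and at least $m$ locations lie within distance $r_i$ of $s_i$. Then*
$$
\mathrm{KL}\le C\,\frac nm\,\log\Big(\frac{2r_{\max}}{r_{\min}}\Big)\log\Big(2+\frac{\rho}{r_{\min}}\Big).
$$
2. *If the locations have diameter at most $D$, and each $g(i)$ contains all predecessors at distance less than $r$, then $\mathrm{KL}\le C(1+D/r)^d\log(2+\rho/r)$ for every $n$.*

Part 1 applies to nearest-neighbor conditioning, with $r_i$ the distance to the $m$th nearest predecessor. Part 2 shows that the radial-neighbors approximation of Zhu et al. (2024), with a fixed radius, has bounded total divergence under fixed-domain asymptotics.

### 4.3 Predictions

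Consider one process of Matérn type at $n$ distinct locations, with latent vector $\mathbf y=(\mathbf y_o,\mathbf y_p)$. At the observed locations $i\in o$, we have responses $z_i=y(s_i)+\tau_i\epsilon_i$ with $\tau_i>0$. (Without noise, Propositions 4 and 5 apply directly to $\mathbf y$.) We use the following schemes of Katzfuss et al. (2020).

- **LF-full** orders the latent variables first. Each conditions on its $m$ nearest latent predecessors, and $z_i$ conditions on $y(s_i)$. We allow any ordering of $\mathbf y$.
- **RF-full** uses the order $(\mathbf z_o,\mathbf y_o,\mathbf y_p)$. A latent variable conditions on the $m$ nearest locations that carry an earlier variable, using the latent value there whenever it is available.
- **RF-stand** predicts $\mathbf y_p$ by nearest-neighbor conditioning in the order $(\mathbf z_o,\mathbf y_p)$.

Let $\mathrm{CKL}$ be the KL divergence between the exact and approximate predictive distributions, averaged over $\mathbf z_o$. With $D$ the diameter of the design, put

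$$
\Delta=2+\frac{\rho+D}{\min_{i\ne j}|s_i-s_j|}.
$$

**Proposition 6.** *Let $m\ge m_0$.*

1. *LF-full with the peeling ordering of $\mathbf y$ has $\mathrm{CKL}(\mathbf y\mid\mathbf z_o)\le Cn/m$.*
2. *For any ordering within the blocks, LF-full and RF-full have $\mathrm{CKL}(\mathbf y\mid\mathbf z_o)\le C(n/m)\log^2\Delta$. The same bound holds for $\mathrm{CKL}(\mathbf y_p\mid\mathbf z_o)$ under RF-stand.*
3. *For $0<\varepsilon\le1$, kriging a response from the $m$ nearest other responses gives at most $1+\varepsilon$ times the exact leave-one-out variance, except at a fraction of at most $C\log\Delta/(\varepsilon m)$ of the observed locations.*

### 4.4 Sharpness

**Proposition 7.** *Consider one Matérn process with unit variance and $\kappa=1$.*

1. *If $n\ge4m+8$, there are distinct locations such that, with $\tau_i=1$, every ordering and all conditioning sets of size at most $m$ give $\mathrm{KL}\ge n/(8m+16)$.*
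2. *Let $\nu>1$ and $C\le J\le m$, and let $m+J$ divide $n$. There are a design, a constant noise level, and an ordering for which nearest-neighbor conditioning has $3^{-J}\le r_i\le10$ and $\mathrm{KL}\ge cnJ^2/m$.*
3. *Let $\nu>1$ and $d\ge2$. For every $m\ge1$, the divergence under nearest-neighbor conditioning and maxmin ordering, started at the most central location, is unbounded over noise-free designs of size $2m+3$.*

Part 1 and Proposition 4 prove (1). Part 2 shows that the product of logarithms in Proposition 5 is needed. The designs in Part 3 consist of a straight track and two points slightly off it.

## 5 Conclusions

For Matérn models, a conditioning-set size of order $1/\varepsilon$ suffices for an error of $\varepsilon$ in every conditional distribution, whatever the design and noise level. In the worst case, this size is necessary even for an average error of $\varepsilon$. The ordering matters: a suitable one removes all dependence on the geometry, while maxmin ordering does not.

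The results have three limitations. First, the constants in Propositions 2 and 4 are very large, so they do not determine $m$ in an application; Proposition 1 is better suited to checking a particular conditional distribution. Second, a small divergence per variable controls the average log score, but not the prediction of every linear combination. Third, the peeling ordering need not place the responses first. We do not know whether conditioning sets other than nearest neighbors can attain $Cn/m$ in every prescribed ordering.

## Appendix A: The comparison process

For a finitely supported real measure $a$, write $\hat a(\omega)=\int e^{\mathrm i\omega\cdot s}a(ds)$. Put $\langle\omega\rangle=(1+|\omega|^2)^{1/2}$ and $L=d+1$.

Localization by cutoff functions is standard in numerical homogenization (Målqvist and Peterseim, 2014). Here we need a cutoff inequality with constant exactly one. It is related to the sharp Gårding inequality (Hörmander, 1985), and its proof uses the IMS localization identity (Simon, 1983).

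**Lemma 1.** *There is a function $0\le\varphi\le1$, depending only on $B$, with $\varphi=1$ on $B$ and $\varphi=0$ outside $2B$, such that the following holds. For each $f$ of Matérn type, there is an even $\tilde f$ with*

$$
\int|\widehat{\varphi a}|^2\tilde f\le\int|\hat a|^2f\quad\text{for all } a, \tag{4}
$$

$$
\tilde f\asymp\sigma^2(\kappa^2+r^{-2}+|\omega|^2)^{-\alpha},
\qquad 0\le f-\tilde f\lesssim (r|\omega|)^{-2L}f. \tag{5}
$$

*Proof.* The assumptions on $f$ are invariant under rescaling. We may thus take $\sigma=1$ and let $B$ be centered at 0 with radius $1/h$. The small constant $h\le1$ is chosen at the end, and until then all constants are independent of $h$.

Let $\theta$ be smooth and radial, with $0\le\theta\le1$, $\theta=0$ for $|\omega|\le1/2$, and $\theta=1$ for $|\omega|\ge1$. Define

$$
F_0=\theta f+(1-\theta)A^{-1}(\kappa^2+1)^{-\alpha},\qquad
F_j=\langle\omega\rangle^{-2j}F_0,\qquad
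\tilde f=F_0-\tfrac12F_L .
$$

Then $F_0\le f$ and $F_0\asymp(\kappa^2+1+|\omega|^2)^{-\alpha}$, so (5) holds once $h$ is fixed. For $0\le j\le L$ and $|\beta|\le L$,

$$
|\partial^\beta F_j|\lesssim\langle\omega\rangle^{-|\beta|}F_j,
\qquad F_j(\omega+\xi)\lesssim\langle\xi\rangle^{2\alpha+2j}F_j(\omega). \tag{6}
$$

Let $K_j$ be the covariance with density $F_j$, and write $\|a\|_j^2=\int|\hat a|^2F_j$. Fix a smooth $\vartheta:\mathbb R^d\to[0,\pi/2]$ that equals 0 for $|s|\le1$ and $\pi/2$ for $|s|\ge2$. Put

$$
\psi(s)=\sin\vartheta(hs),\qquad \psi_c(s)=\cos\vartheta(hs),\qquad \varphi=1-\psi^{2L}.
$$

*Step 1: commutator estimate.* For $1\le t\le L$ and $j,j_1,j_2\in\{0,\dots,L\}$ with $j_1+j_2=2j+t$, we claim that

$$
\Big|\iint(\psi(s)-\psi(s'))^tK_j(s-s')\,a(ds)\,b(ds')\Big|\lesssim h^t\|a\|_{j_1}\|b\|_{j_2}. \tag{7}
$$

There is a fixed Schwartz function $\zeta$ with

$$
\psi(s)-\psi(s')=\int e^{\mathrm ih\xi\cdot s'}\big(e^{\mathrm ih\xi\cdot(s-s')}-1\big)\zeta(\xi)\,d\xi .
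$$

Write $D_\xi F=F(\cdot-h\xi)-F$. The double integral in (7) equals

$$
\int\hat a(\omega)\,\overline{\hat b\big(\omega-h\textstyle\sum_k\xi_k\big)}\,(D_{\xi_1}\cdots D_{\xi_t}F_j)(\omega)\,d\omega\prod_{k=1}^t\zeta(\xi_k)\,d\xi_k .
$$

By (6), the absolute value of the iterated difference is at most

$$
Ch^tF_{j_1}(\omega)^{1/2}F_{j_2}\big(\omega-h\textstyle\sum_k\xi_k\big)^{1/2}\prod_k\langle\xi_k\rangle^C.
$$

The Cauchy–Schwarz inequality in $\omega$ now gives (7). The same proof applies to $\psi_c$.

We also have the identity

$$
\psi(s)\psi(s')+\psi_c(s)\psi_c(s')=1-\tfrac12(\psi(s)-\psi(s'))^2-\tfrac12(\psi_c(s)-\psi_c(s'))^2.
$$

Together with (7) for $t=2$, it yields

$$
\|\psi a\|_0^2\le(1+Ch^2)\|a\|_0^2. \tag{8}
$$

*Step 2: interpolation.* Put $Y_j=\|\psi^{L-j}a\|_j$ and $Y_*=\max_{0\le j\le L}Y_j$. For $0<j<L$, move one factor $\psi$ from $s'$ to $s$ in the double integral for $Y_j^2$. Cauchy–Schwarz bounds the resulting term, and (7) bounds the error:

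$$
Y_j^2\le Y_{j-1}Y_{j+1}+ChY_jY_{j+1}.
$$

Hence $Y_j\le\frac12(Y_{j-1}+Y_{j+1})+ChY_*$, and the sequence $Y_j-ChY_*\,j(L-j)$ is convex. Its maximum occurs at an endpoint. For small $h$, it follows that $Y_*\le2(Y_0+Y_L)$.

*Step 3: conclusion.* Expand $\psi(s)^L=\sum_{t=0}^L\binom Lt(\psi(s)-\psi(s'))^t\psi(s')^{L-t}$. By (7),

$$
\iint\psi(s)^{2L}K_0(s-s')\,a(ds)\,a(ds')\ge Y_0^2-ChY_0Y_*.
$$

By (8), $\|\psi^{2L}a\|_0^2\le(1+Ch)Y_0^2$. Therefore

$$
\|\varphi a\|_0^2\le\|a\|_0^2-Y_0^2+Ch(Y_0^2+Y_L^2).
$$

Moreover, $Y_L\le\|\varphi a\|_L+\|\psi^{2L}a\|_0\le\|\varphi a\|_L+2Y_0$. For a sufficiently small constant $h$, we obtain $\|\varphi a\|_0^2-\frac12\|\varphi a\|_L^2\le\|a\|_0^2$, which implies (4). ∎

Let $\tilde\Sigma$ be the covariance matrix in (2) under the densities $\tilde f_l$, and let the subscript $N$ denote principal submatrices. By (5),

$$
\tilde\Sigma\preceq\Sigma\preceq C(1+\rho/r)^C\,\tilde\Sigma. \tag{9}
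$$

The reproducing-kernel norm for $\tilde f$ is given by $\|w\|_{\tilde f}^2=(2\pi)^{-2d}\int|\hat w|^2/\tilde f$. By Cauchy–Schwarz,

$$
\Big|\int w\,da\Big|^2\le\|w\|_{\tilde f}^2\int|\hat a|^2\tilde f. \tag{10}
$$

**Lemma 2.** *Let $\mu_1\ge\mu_2\ge\dots\ge0$ be the eigenvalues of $\tilde\Sigma_N^{-1}(\Sigma_N-\tilde\Sigma_N)$. Then*

$$
\sum_j\frac{\mu_j}{1+\mu_j}\le C,\qquad \sum_j\log(1+\mu_j)\le C\log(2+\rho/r).
$$

*Proof.* By (9), it suffices to show that $\sum_{j>k}\mu_j\le C$ for some $k\le C$. Rescale so that $B$ is the unit ball. For $b\in\mathbb R^N$, put $a_l=\sum_{i\in N}b_ic_{il}\delta_{s_i}$. Then

$$
b^\top(\Sigma_N-\tilde\Sigma_N)b=\sum_l\int|\hat a_l|^2(f_l-\tilde f_l).
$$

Fix $l$ and drop this index. All traces below are relative to $\tilde\Sigma_N$. For complex $w$, the quadratic form $b\mapsto|\int w\,da|^2$ has rank at most two, so (10) bounds its trace by $2\|w\|_{\tilde f}^2$. Fix $\chi\in C_c^\infty$ with $\chi=1$ on $2B$.

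For $|\omega|\ge1$, take $w(s)=\chi(s)e^{\mathrm i\omega\cdot s}$. By (5), $\|w\|_{\tilde f}^2\lesssim1/\tilde f(\omega)$ and $f(\omega)\lesssim\tilde f(\omega)$. These frequencies contribute a trace of at most $C\int_{|\omega|\ge1}|\omega|^{-2L}d\omega\le C$.

For $|\omega|<1$, fix an integer $R>\alpha$. Write $e^{\mathrm i\omega\cdot s}=T_\omega(s)+E_\omega(s)$, where $T_\omega$ is the Taylor polynomial of degree $R-1$ at 0. Then

$$
|\hat a(\omega)|^2\le2\Big|\int T_\omega\,da\Big|^2+2\Big|\int\chi E_\omega\,da\Big|^2.
$$

After integration in $\omega$, the first term gives a form of bounded rank, because it depends only on the moments of $a$ of degree less than $R$. All derivatives of $\chi E_\omega$ up to order $R$ are $O(|\omega|^R)$. Hence

$$
\|\chi E_\omega\|_{\tilde f}^2\,f(\omega)\lesssim|\omega|^{2R}\Big(\frac{\kappa^2+1}{\kappa^2+|\omega|^2}\Big)^{\alpha}\le1,
$$

and the second term contributes a bounded trace.

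Thus $\Sigma_N-\tilde\Sigma_N$ is dominated by the sum of two positive semidefinite forms, one of bounded rank and one of bounded trace. Weyl's eigenvalue inequality completes the proof. ∎

## Appendix B: Leave-one-out interpolants

Lemma 2 alone does not imply Proposition 2, because a rank-one change of a general covariance matrix can alter every leave-one-out variance drastically. The following lemma excludes this in model (2).

**Lemma 3.** *Let $\tilde Q=\tilde\Sigma_N^{-1}$. Every $E\subset N$ has a subset $J$ with $|J|\ge c|E|$ and $\tilde Q_{JJ}\preceq C\operatorname{diag}(\tilde Q_{JJ})$.*

The proof combines several interpolants so that their Taylor polynomials cancel, and then cuts off the result. Such arguments are familiar from Whitney extension theory (Fefferman, 2005; Fefferman et al., 2014). We first need suitable regions and a bound for the cutoffs.

### B.1 Annuli in an arbitrary point set

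Lemma 4 uses backward analysis of a random order (Seidel, 1993). The charging argument in Lemma 5 resembles those for hierarchies of nets (Har-Peled and Mendel, 2006).

**Lemma 4.** *Let $X$ consist of $M$ distinct points in Euclidean space, and let $1\le M_0\le M$. There are disjoint $Z,Y\subset X$ with $|Z|=M_0$ and $|Y|\ge M_0\log(M/M_0)$ such that the open balls with centers $y\in Y$ and radii $\operatorname{dist}(y,Z)/3$ are disjoint.*

*Proof.* Order $X$ uniformly at random, and let $Z$ be the first $M_0$ points. Let $Y$ consist of the later points whose nearest predecessor lies in $Z$, with ties resolved by a fixed rule. The nearest predecessor of the $t$th point has a uniformly distributed position in $\{1,\dots,t-1\}$. Hence

$$
\mathbb E|Y|=\sum_{t=M_0+1}^M\frac{M_0}{t-1}\ge M_0\log(M/M_0).
$$

If $y'\in Y$ precedes $y\in Y$, then $\operatorname{dist}(y,Z)\le|y-y'|$, and so $\operatorname{dist}(y',Z)\le2|y-y'|$. The two balls are therefore disjoint. ∎

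**Lemma 5.** *For every integer $k\ge1$, there are $c,C>0$, depending only on $k$ and $d$, with the following property. For any set $X\subset\mathbb R^d$ of $M\ge C$ distinct points, there are at least $cM$ annuli such that:*

- *no point of $\mathbb R^d$ lies in more than $C$ annuli;*
- *each annulus contains $k$ designated points of $X$, whose distances from its center differ pairwise by factors of at least two;*
- *no point is designated twice.*

*Proof.* Take $Z$ and $Y$ from Lemma 4, with $M_0$ chosen below. Put $Z$ in maxmin order. Let $\ell_z$ be the distance from $z$ to its predecessors, with $\ell_z=\infty$ for the first point. For $t\in\mathbb Z$, the set $Z_t=\{z:\ell_z\ge2^t\}$ is $2^t$-separated, and every point of $Z$ is within $2^t$ of it. Consider the shells

$$
S(z,t)=\{s:2^t\le|s-z|<2^{t+1}\},\qquad z\in Z_t.
$$

Until the last line, constants depend only on $d$.

For $y\in Y$, let $t$ be the least integer with $\operatorname{dist}(y,Z_t)<2^{t+1}$. Then $\operatorname{dist}(y,Z_t)\ge\operatorname{dist}(y,Z_{t-1})\ge2^t$. Assign $y$ to the shell $S(z,t)$ of a nearest $z\in Z_t$, and call that shell *occupied*. Since $\operatorname{dist}(y,Z)\ge2^{t-1}$, the disjoint balls in Lemma 4 show that each shell receives $O(1)$ points. Thus at least $c|Y|$ shells are occupied.

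Call $S(z,t)$ *crowded* if some $z'\in Z$ satisfies $2^{t-1}\le|z'-z|\le2^{t+2}$. In that case, some $z''\in Z_{t-2}$ satisfies $0<|z''-z|\le2^{t+3}$. Charge the shell to the later of $z$ and $z''$, whose $\ell$-value lies in $[2^{t-2},2^{t+3}]$. The charged point determines $t$ up to six choices. By separation, it then determines $z$ up to $O(1)$ choices. Hence $O(M_0)$ shells are crowded.

A point $s$ of an uncrowded shell satisfies $2^{t-1}\le\operatorname{dist}(s,Z)\le2^{t+1}$. This again leaves $O(1)$ choices of $(z,t)$, so the uncrowded shells have bounded overlap.

For each center, group its uncrowded shells into maximal runs of consecutive $t$. There are $O(M_0)$ runs in total. Divide the occupied shells of each run into consecutive blocks of $2k$, discarding the remainder. For each block, form the annulus consisting of all shells from its first to its last. Designate one assigned point from every second occupied shell of the block.

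This produces at least $(c|Y|-CM_0)/(2k)-CM_0$ annuli. With $M_0=\lfloor Me^{-C'k}\rfloor$ and $C'$ large, their number is at least $M_0$. ∎

### B.2 Cutoffs near a point

Write $[w]_\alpha^2=\int|\hat w|^2|\omega|^{2\alpha}d\omega$, and let $\Delta_uw=w(\cdot+u)-w$. For any integer $R>\alpha$, Plancherel's theorem gives

$$
[w]_\alpha^2=C_{R,\alpha,d}\iint|\Delta_u^Rw(s)|^2\,|u|^{-d-2\alpha}\,ds\,du. \tag{11}
$$

**Lemma 6.** *Let $\alpha=\nu+d/2$, $z\in\mathbb R^d$, and $t_0\in\mathbb R$. The Sobolev space $H^\alpha(\mathbb R^d)$ has a subspace $W$ of codimension at most $\binom{\lfloor\nu\rfloor+d}{d}$ with the following property. Suppose that $\chi\in C_c^\infty(\mathbb R)$ satisfies $|\chi|\le1$ and $|\chi^{(j)}(t)|\le A_j/(1+|t|)$ for $j\ge1$. Put $\phi(s)=\chi(\log_2|s-z|-t_0)$. Then*

$$
[\phi w]_\alpha\le C[w]_\alpha\qquad(w\in W),
$$

*where $C$ depends only on $\nu$, $d$, and the $A_j$.*

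*Proof.* By translation and scaling, take $z=0$ and $t_0=0$. Put $\lambda(s)=(1+|\log_2|s||)^{-1}$.

*Step 1: a Hardy inequality.* Let $w=\sum_{j\in\mathbb Z}w_j$ be a Littlewood–Paley decomposition, with $\hat w_j$ supported where $|\omega|\asymp2^j$. Put $\gamma_j=2^{j\alpha}\|w_j\|_{L^2}$. Then $\sum_j\gamma_j^2\lesssim[w]_\alpha^2$, and Bernstein's inequality gives $\|\partial^\beta w_j\|_\infty\lesssim2^{j(|\beta|-\nu)}\gamma_j$. Define $W$ by the conditions

$$
\partial^\beta w(0)=0\quad(|\beta|<\nu),\qquad
\sum_{j\le0}\partial^\beta w_j(0)=0\quad(|\beta|=\nu).
$$

The second group of conditions is present only for integer $\nu$.

Let $w\in W$, $t\in\mathbb Z$, and $|s|\le2^{-t}$. The terms $w_j(s)$ with $j>t$ contribute at most $C\sum_{j>t}2^{-j\nu}\gamma_j$. Expand $\sum_{j\le t}w_j$ at 0 to degree $\lfloor\nu\rfloor$. Up to constants:

- a coefficient with $|\beta|<\nu$ is bounded by $\sum_{j>t}2^{j(|\beta|-\nu)}\gamma_j$;
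- a coefficient with $|\beta|=\nu$ is bounded by $\sum_{|j|\le|t|}\gamma_j$;
- the remainder is bounded by $2^{-t\nu}\sum_{j\le t}2^{-(t-j)(\lfloor\nu\rfloor+1-\nu)}\gamma_j$.

Consequently,

$$
2^{t\nu}\sup_{|s|\le2^{-t}}|w(s)|\lesssim\sum_j2^{-c|j-t|}\gamma_j+\sum_{|j|\le|t|}\gamma_j .
$$

Divide by $1+|t|$, square, and sum over $t$. Young's inequality and the discrete Hardy inequality give

$$
\int|w(s)|^2\lambda(s)^2|s|^{-2\alpha}ds\lesssim[w]_\alpha^2. \tag{12}
$$

*Step 2: the product.* Fix an integer $R>\alpha$, and apply (11) with order $2R$ to

$$
\Delta_u^{2R}(\phi w)(s)=\sum_{j=0}^{2R}\binom{2R}{j}\Delta_u^j\phi(s)\,\Delta_u^{2R-j}w(s+ju).
$$

The terms with $j\le R$ contribute $O([w]_\alpha^2)$, because $\phi$ is bounded. For $j>R$, expand the difference of $w$ and shift $s$. By (12), it then suffices to prove, for $j\le i\le2R$, that

$$
\int|\Delta_u^j\phi(s-iu)|^2|u|^{-d-2\alpha}du\lesssim\lambda(s)^2|s|^{-2\alpha}. \tag{13}
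$$

For $|u|\le|s|/(4R)$, the derivative bounds give $|\Delta_u^j\phi(s-iu)|\lesssim\lambda(s)(|u|/|s|)^j$.

For larger $u$, we use $|\chi(t')-\chi(t)|\lesssim|t'-t|/(1+|t|)$. This follows from the derivative bound if $|t'-t|\le(1+|t|)/2$, and from $|\chi|\le1$ otherwise. The coefficients of a difference sum to zero, so

$$
|\Delta_u^j\phi(s-iu)|\lesssim\lambda(s)\sum_{l=1}^{2R}\Big|\log\frac{|s-lu|}{|s|}\Big| .
$$

Integrating the two bounds proves (13), because $j>\alpha$ and logarithmic singularities are square integrable. ∎

### B.3 Proof of Lemma 3

We may assume that the locations are distinct. Indeed, $\tilde Q$ is continuous in the locations and there are finitely many choices of $J$, so the general case follows by perturbation. We may also assume that $|E|\ge C$, since otherwise a singleton suffices.

Let $\mathcal H$ be the Hilbert space of tuples $U=(w_1,\dots,w_q,\eta)$, with $w_l\in H^{\alpha_l}$, $\eta\in\mathbb R^N$, and

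$$
\|U\|^2=\sum_l\|w_l\|_{\tilde f_l}^2+|\eta|^2.
$$

Define $T:\mathcal H\to\mathbb R^N$ by $(TU)_i=\sum_lc_{il}w_l(s_i)+\tau_i\eta_i$. Then $TT^*=\tilde\Sigma_N$, and hence

$$
b^\top\tilde Qb=\min\{\|U\|^2:TU=b\}. \tag{14}
$$

By (5),

$$
\sigma_l^2\|w\|_{\tilde f_l}^2\asymp(\kappa_l^2+r^{-2})^{\alpha_l}\|w\|_{L^2}^2+[w]_{\alpha_l}^2. \tag{15}
$$

A function $\phi$ acts on $U$ by multiplying each $w_l$ by $\phi$ and each $\eta_i$ by $\phi(s_i)$. Thus $(T(\phi U))_i=\phi(s_i)(TU)_i$. By (14), each $j\in E$ has an interpolant $U_j$ with $\|U_j\|=1$ and $TU_j=\tilde Q_{jj}^{-1/2}e_j$.

Put $k_0=\sum_l\binom{\lfloor\nu_l\rfloor+d}{d}$, and apply Lemma 5 to the locations in $E$ with $k=\lceil e^{k_0+3}\rceil$. We find one localized interpolant in each annulus.

Fix an annulus with center $z$. For its designated points, the numbers $t_j=\log_2|s_j-z|$ are 1-separated. Apply Lemma 4 to these numbers with $M_0=1$. It gives one of them, denoted $t_0$, and $k_0+3$ others for which the intervals

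$$
I_j=\{t:|t-t_j|<|t_j-t_0|/3\}
$$

are disjoint. Discard the leftmost and rightmost intervals. The remaining $k_0+1$ intervals correspond to radii inside the annulus.

Requiring each component $w_l$ to lie in its subspace from Lemma 6 imposes at most $k_0$ linear conditions. Some nontrivial combination $U=\sum_ja_jU_j$ over the remaining $k_0+1$ indices satisfies them. Normalize it so that $\max_j|a_j|=a_i=1$, which gives $\|U\|\le k_0+1$.

Take a fixed smooth bump $\chi_0$ supported in $(-1,1)$, with $\chi_0(0)=1$ and $|\chi_0|\le1$. Set

$$
\phi(s)=\chi_0\Big(\frac{3(\log_2|s-z|-t_i)}{|t_i-t_0|}\Big),\qquad V_i=\phi U.
$$

Since $|t_i-t_0|\ge1$, Lemma 6 applies with absolute constants $A_j$. Together with (15), it gives $\|V_i\|\le C$. The function $\phi$ equals one at $s_i$ and vanishes at the other $k_0$ points of the combination. Hence $TV_i=\tilde Q_{ii}^{-1/2}e_i$, and $V_i$ is supported in the annulus.

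Let $J$ collect these indices $i$, one per annulus, so that $|J|\ge c|E|$. The supports of the $V_i$ have bounded overlap. In particular, for fixed $(s,u)$, only boundedly many supports meet $\{s,s+u,\dots,s+Ru\}$. Pointwise Cauchy–Schwarz in (11), in the $L^2$ norms, and in the noise coordinates therefore gives

$$
\Big\|\sum_{i\in J}b_iV_i\Big\|^2\le C\sum_{i\in J}b_i^2.
$$

By (14), this is the assertion. ∎

## Appendix C: Proofs

**Proof of Proposition 1.** Let $\Phi=\operatorname{diag}(\varphi(s_j))$. Applying (4) to each process, and using $|\varphi|\le1$ for the noise, gives $\Phi\tilde\Sigma\Phi\preceq\Sigma$.

Let $b$ be the coefficient vector of the residual $x_i-\mathbb E(x_i\mid\mathbf x_P)$. Then $\Phi b$ is supported on $(P\cap N)\cup\{i\}$ and has $i$th entry one. Thus

$$
\tilde v(i\mid P\cap N)\le b^\top\Phi\tilde\Sigma\Phi b\le b^\top\Sigma b=v(i\mid P).
$$

The other inequality holds because conditioning reduces Gaussian variances. ∎

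**Proof of Proposition 2.** Put $Q=\Sigma_N^{-1}$, so that $v(i\mid N\setminus\{i\})=1/Q_{ii}$, and similarly for $\tilde Q$. Let $E=\{i\in N:\tilde Q_{ii}>(1+\varepsilon)Q_{ii}\}$, and take $J\subset E$ from Lemma 3. Let $S$ be diagonal, with entries $\tilde Q_{ii}^{-1/2}$ for $i\in J$ and zero otherwise.

Write $\tilde Q-Q=\tilde Q^{1/2}G\tilde Q^{1/2}$. The eigenvalues of $G$ are $\mu_j/(1+\mu_j)$. By Lemmas 2 and 3,

$$
\frac\varepsilon2|J|\le\sum_{i\in J}\Big(1-\frac{Q_{ii}}{\tilde Q_{ii}}\Big)
=\operatorname{tr}\big(G\tilde Q^{1/2}S^2\tilde Q^{1/2}\big)
\le\operatorname{tr}(G)\,\|S\tilde QS\|\le C.
$$

Hence $|E|\le C/\varepsilon$. The second inequality in the statement follows from Proposition 1. ∎

**Proof of Proposition 3.** We have $\tilde v\le v$ by (9). Using Proposition 1 and then adding nonnegative terms, the sum is at most

$$
\sum_{i\in N}\log\frac{v(i\mid P_i\cap N)}{\tilde v(i\mid P_i\cap N)}
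=\log\frac{\det\Sigma_N}{\det\tilde\Sigma_N}=\sum_j\log(1+\mu_j).
$$

Lemma 2 gives the result. ∎

**Proof of Proposition 4.** Assume first that the locations are distinct. Consider one step, with ball $B$ of radius $r$. Let $C_0$ be the constant in Proposition 2, and choose $m_0$ so that $m'\ge\max(2,2C_0)$. Then $r>0$.

Apply Proposition 2 to the remaining variables with $\varepsilon=2C_0/m'$. At most $m'/2$ indices in $B$ are exceptional, so the selected index $i$ is not. Its predecessors are exactly the other remaining variables, and hence

$$
v(i\mid N\setminus\{i\})\le(1+2C_0/m')\,v(i\mid P_i).
$$

By minimality of $r$, a set of diameter less than $r$ contains at most $m'-1$ remaining locations. The concentric ball of radius $4r$ thus contains at most $C_d(m'-1)\le m$ of them. The $m$ nearest predecessors of $i$ therefore include all those at distance less than $3r$, and so $g(i)\supset N\setminus\{i\}$. The first $m+1$ conditionals are exact, and (3) gives the bound on $\mathrm{KL}$.

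For repeated locations, take a sequence of distinct perturbations converging to the design. Along a subsequence, the ordering and conditioning sets are constant. In the limit, these sets are still nearest-neighbor sets, and the variance bounds persist because $\Sigma$ is nonsingular. ∎

**Proof of Proposition 5.** For Part 1, consider the indices with $2^t\le r_i<2^{t+1}$. Choose a maximal $(2^t/3)$-separated subset of their locations. The closed balls of radius $2^t/3$ around these centers cover the class.

Each center has at least $m$ locations within distance $2^{t+1}$. By separation, each location is counted by $O(1)$ centers. Hence there are at most $Cn/m$ balls.

If $i$ is in the class and $s_i$ lies in such a ball $B$, then $g(i)$ contains all predecessors in $2B$. By Proposition 3, each ball contributes at most $C\log(2+\rho/r_{\min})$ to (3). There are $O(\log(2r_{\max}/r_{\min}))$ classes, which proves Part 1.

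For Part 2, cover the locations by $O((1+D/r)^d)$ balls of radius $r/3$, and apply Proposition 3 to each. ∎

**Proof of Proposition 6.** By the chain rule for KL divergence, each $\mathrm{CKL}$ is at most the corresponding joint divergence. For LF-full, the response conditionals are exact, so the joint divergence equals that of $\mathbf y$. Propositions 4 and 5 then apply. For RF-stand, apply Proposition 5 to $(\mathbf z_o,\mathbf y_p)$.

For RF-full, the factors for $\mathbf z_o$ do not affect $\hat p(\mathbf y\mid\mathbf z_o)$, so we may take them to be exact. Adding $z_j$ to a conditioning set that contains $y(s_j)$ changes no latent conditional. After these additions, Proposition 5 applies with $r_i$ equal to the distance to the farthest of the $m$ conditioning locations. This distance lies between the smallest separation and $D$.

For Part 3, let $r_i$ be the distance to the $m$th nearest other observed location. The covering in the preceding proof uses at most $C(|o|/m)\log\Delta$ balls. By Proposition 2, each accounts for at most $C/\varepsilon$ exceptions. ∎

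**Proof of Proposition 7.** For Part 1, first let all locations coincide. The variance of one variable given $k$ others is then $(k+2)/(k+1)$. For $i\ge2m+4$, the $i$th logarithm in (3) is at least

$$
\log\frac{m+2}{m+1}-\log\frac{i+1}{i}\ge\frac1{m+2}-\frac1i\ge\frac1{2m+4}.
$$

There are more than $n/2$ such indices, so $\mathrm{KL}>n/(8m+16)$. There are finitely many orderings and conditioning sets, so the inequality persists under a small perturbation to distinct locations.

For Parts 2 and 3, fix $0<\gamma<\min(1,\nu-1)$. If $\sum_ja_j=0$ and $\sum_ja_ju_j=0$, then

$$
\Big|\sum_ja_je^{\mathrm ih\omega\cdot u_j}\Big|\le C_{a,u}\min(1,|h\omega|^2)\le C_{a,u}|h\omega|^{1+\gamma}.
$$

Since $\int|\omega|^{2+2\gamma}f<\infty$, it follows that

$$
\operatorname{var}\sum_ja_j\,y(hu_j)\le C_{a,u}\,h^{2+2\gamma}. \tag{16}
$$

For Part 2, let $\tau_i=9^{-J}$. A block consists of $m$ responses at the origin, followed by responses at $3^{-l}e_1$ for $l=1,\dots,J$. Repeat this block $n/(m+J)$ times, translating by $10e_1$ each time. Then $3^{-J}\le r_i\le10$.

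The response at $3^{-l}e_1$ conditions only on the $m$ responses at the origin. Its approximate conditional variance is at least $\operatorname{var}(y(3^{-l}e_1)\mid y(0))\ge c\,9^{-l}$. For $l\ge2$, we can instead interpolate linearly between the origin and $3^{-(l-1)}e_1$. By (16), the exact conditional variance is at most $C9^{-l(1+\gamma)}$, including the noise. Each block thus contributes at least $\frac12\sum_{l=2}^J(\gamma l\log9-C)\ge cJ^2$ to (3).

For Part 3, take the points $jhe_1$ for $j=-m,\dots,m$, together with

$$
s_\pm=h\big(\pm(m-0.1)e_1+0.1e_2\big).
$$

Maxmin ordering selects the origin, then the two endpoints, then the other points on the axis, and finally $s_\pm$. By symmetry, suppose that $s_+$ is last. Its $m$ nearest predecessors lie on the axis.

Apply (10), with $f$ in place of $\tilde f$, to a fixed $w\in C_c^\infty$ that equals the second coordinate near the origin. This shows that the approximate conditional variance at $s_+$ is at least $ch^2$ for small $h$. On the other hand, (16) applies to

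$$
y(s_+)-y(s_-)-(2m-0.2)\big(y(he_1)-y(0)\big),
$$

so the exact conditional variance is at most $C_mh^{2+2\gamma}$. Hence $\mathrm{KL}\to\infty$ as $h\to0$. ∎
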